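\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Disk}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SLE}{\mathit{SLE}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Markovian lattice curves and natural parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a random lattice curve has the domain Markov property and converges to $\SLE_\kappa$, $\kappa<8$, modulo reparametrization, uniformly over domains. We prove that it also converges in the natural parametrization, provided it satisfies the usual bound on unforced crossings and a weak irreducibility condition. The proof uses no observable, no rate of convergence and no separation of arms. We apply it to loop-erased walk on periodic planar graphs and to critical random-cluster interfaces.
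\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Donsker's theorem describes both the shape of a random walk and the time taken to trace it. Most theorems of convergence to $\SLE$ describe only the shape, since they use the capacity parametrization, which does not count steps. A candidate for the limit of the step count, the natural parametrization, was introduced by Lawler and Sheffield \cite{LS} and constructed for all $\kappa<8$ by Lawler and Zhou \cite{LZ}. Lawler and Rezaei \cite{LR} identified it with Minkowski content. The question behind \cite{LS,LZ} is whether lattice curves, run at constant speed, converge to $\SLE$ in this parametrization.

So far the question has been answered one model at a time. For site percolation on the triangular lattice, Holden, Li and Sun \cite{HLS} built on the arm couplings of Garban, Pete and Schramm \cite{GPS}. For loop-erased walk on $\mathbb Z^2$, Lawler and Viklund \cite{LV} used a separation lemma and the sharp one-point function of \cite{BLV}; see also \cite{AKM}. The frontier of random walk is treated in \cite{GLLLS}. The recent preprint \cite{O1} proves convergence of the counting measure for random-cluster interfaces in a square, for $1\le q<4$, using transfer matrices and arm couplings. All of these proofs analyze the model conditioned on a rare event, namely that the curve passes through a given microscopic place.

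We show that this analysis can be avoided. For a Markovian curve, convergence of the shape implies convergence of the step count under two further conditions, both about events of positive probability (Theorem~\ref{main}). The normalization is regularly varying with index $1+\kappa/8$. In particular, the convergence theorem of \cite{LV} extends, with such a normalization, from $\mathbb Z^2$ to periodic planar graphs (Theorem~\ref{examples}).

The proof is a maximum principle. Consider the mean number of steps per unit of Minkowski content, and its largest and smallest values over all domains. A law of large numbers shows that in a maximizing domain every piece of the curve has the largest density, and that in a minimizing domain every piece has the smallest. If the two curves can share a piece, the two densities are equal. As in \cite{LZ}, the technical issue is uniform integrability. Here we can prove it at first only on special scales, and an induction then shows that all large scales are special.

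Several ingredients have precedents. Comparison of two measures through mesoscopic boxes appears in \cite{GPS,LV}. Optimal upper and lower constants are used in the uniqueness proof of Gwynne and Miller for the Liouville metric \cite{GM}. Our special scales are P\'olya peaks. Lemma~\ref{noreturn} is close to estimates in \cite{KS,LW}, and the second moment in Lemma~\ref{ui} is bounded by Khas'minskii's method.

\subsection{Notation}

Fix $0<\kappa<8$ and let $d=1+\kappa/8$. Constants may depend on $\kappa$ and on the model. We write $B(z,r)$ for an open disk and $\Disk=B(0,1)$. Unless stated otherwise, curves are compared in the uniform metric modulo reparametrization.

Let $D$ be simply connected, with distinct prime ends $a,b$, and let $F$ map $(D,a,b)$ conformally onto $(\mathbb H,0,\infty)$. Set
\[
S(z)=\sin\arg F(z),\qquad \Upsilon(z)=\frac{\operatorname{Im}F(z)}{|F'(z)|},\qquad
G(z)=\hat c\,\Upsilon(z)^{d-2}S(z)^{8/\kappa-1},
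\]
with $\hat c$ as in Theorem~\ref{LRthm} below. By the Koebe and Harnack inequalities, $\Upsilon(z)\asymp\dist(z,\partial D)$, and $G$ varies by a bounded factor on $B(z,\dist(z,\partial D)/2)$. For a curve $\gamma$, define the measure
\[
\mu^\rho(V)=\rho^{d-2}\operatorname{Area}\{z\in V:\dist(z,\gamma)\le\rho\}.
\]
The Minkowski content of a compact set is the limit, as $\rho\to0$, of $\rho^{d-2}$ times the area of its $\rho$-neighborhood.

\subsection{Review of natural parametrization}

The following facts are from \cite{LR}. See \cite[Section 2]{Zh} for their form in general domains.

\begin{known}\label{LRthm}
There are $\hat c>0$ and $u\in(0,1]$ such that the following holds for $\SLE_\kappa$ in any $(D,a,b)$.
\begin{itemize}
\item If $\rho\le\dist(z,\partial D)/2$, then, with a uniform error term,
\[
\Prob\{\dist(z,\gamma)\le\rho\}=\rho^{2-d}G(z)\bigl[1+O\bigl((\rho/\dist(z,\partial D))^u\bigr)\bigr].
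\]
\item As $\rho\to0$, $\mu^\rho$ converges vaguely on $D$, in probability, to a nonatomic measure $\mu$ carried by $\gamma$, and $\E\mu(V)=\int_VG$.
\item Almost surely, every nontrivial subarc $K\subset D$ has Minkowski content $\mu(K)>0$, and the images of time intervals with disjoint interiors meet in a $\mu$-null set.
\end{itemize}
\end{known}

When $\mu(D)<\infty$, the natural parametrization is the one for which $\mu(\gamma[0,t])=t$.

\subsection{Discrete curves}

A \emph{state} $s$ consists of a bounded simply connected domain $D_s$ with locally connected boundary, two distinct prime ends $a,b$, and a finitely supported law $\Prob_s$ on simple polygonal curves from $a$ to $b$. A curve is defined on an interval $[0,|\gamma|]$ of integer length, and it lies in $D_s$ apart from its endpoints. Each step $\gamma[k,k+1]$ has diameter at most $1$, and a disk of radius $1$ contains at most $C$ of the points $\gamma(k)$. Let $\nu$ be the counting measure of $\gamma(1),\dots,\gamma(|\gamma|)$, and let $(\F_k)$ be the filtration of the curve.

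A \emph{model} is a family of states with the domain Markov property: given $\gamma[0,k]$ with $k<|\gamma|$, the rest of the curve is distributed according to a state of the family with domain $D_s\setminus\gamma[0,k]$ and marked points $\gamma(k),b$.

Let $R_n\to\infty$. States $s_n$ \emph{converge at scale $R_n$} if there are conformal maps $\varphi_n:\Disk\to D_{s_n}$ such that the preimages of the marked points converge to two distinct points, and
\[
\psi_n=(\varphi_n-\varphi_n(0))/R_n
\]
converges locally uniformly to a conformal map $\psi$. We call $\varphi_n(0)$ the base point and $D=\psi(\Disk)$ the limit domain; it may be unbounded. We write $\gamma_n,\nu_n$ for the images of $\gamma,\nu$ under $w\mapsto(w-\varphi_n(0))/R_n$. We assume that the model contains at least one such sequence.

A point $z\in D_s$ is \emph{$\theta$-regular at scale $r$} if $r\le\dist(z,\partial D_s)\le r/\theta$ and $S(z)\ge\theta$. Our hypotheses are the following.

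\begin{itemize}
\item[(C)] \emph{Convergence.} If $s_n$ converges at scale $R_n$, then $\psi_n^{-1}(\gamma_n)$ converges in law to $\SLE_\kappa$ in $\Disk$ between the limiting marked points.

\item[(G)] \emph{Crossings.} There are $C,\alpha>0$ with the following property. Let $\tau$ be a real-valued stopping time and $D_\tau=D_s\setminus\gamma[0,\tau]$. Let $A$ be an annulus with radii $1\le r<R$ whose inner circle meets $\partial D_\tau$. Call a crossing of $A$ \emph{unforced} if it lies in a component of $A\cap D_\tau$ that does not separate $\gamma(\tau)$ from $b$. Given $\gamma[0,\tau]$, the probability of a later unforced crossing is at most $C(r/R)^\alpha$.

\item[(L)] \emph{Local overlap.} For each $\theta>0$ there is $c>0$ such that the following holds for large $r$. If $z,z'$ are $\theta$-regular at scale $r$ for states $s,s'$, then the two curves can be coupled so that, with probability at least $c$, the first has a subpath in $B(z,r/2)$ of diameter at least $cr$, a translate of which is a subpath of the second in $B(z',r/2)$.
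\end{itemize}

Condition (G) is that of Kemppainen and Smirnov \cite{KS}, the standard means of passing from convergence of driving functions to (C). Something like (L) is needed. Indeed, take a model and add a copy of it in which every step is cut into two. The union still satisfies (C) and (G), but no single normalization can serve both halves.

\subsection{Mean number of visits}

A \emph{size} is a number $16^j$, $j\ge0$. A \emph{square} $Q$ is a half-open axis-parallel square whose side $r$ is a size. Its center is $z_Q$. The pair $(s,Q)$ is \emph{admissible} if $B(z_Q,2r)\subset D_s$. For such a pair let
\[
m(s,Q)=\E_s\nu(Q),\qquad g(s,Q)=r^{-d}\int_QG .
\]
There is a constant $C_1$ with $g\le C_1$. The pair is \emph{regular} if $g\ge g_0$, where the constant $g_0>0$ is fixed in Lemma~\ref{generation}. Define
\begin{align*}
N^+(r)&=1\vee\sup\{m(s,Q):(s,Q)\text{ admissible of side }r\},\\
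N^-(r)&=\inf\{m(s,Q):(s,Q)\text{ regular of side }r\}.
\end{align*}

\begin{lemma}\label{growth}
Assume {\rm(C)} and {\rm(G)}. For all large sizes $r$, regular pairs of side $r$ exist and $N^-(r)\ge1$. There is $c_1\in(0,1]$ such that for every $\eps>0$ there is $r_\eps$ with
\[
N^-(R)\ge c_1(R/r)^{d-\eps}N^-(r)\qquad\text{for all sizes } r_\eps\le r\le R .
\]
\end{lemma}

Let $R_n\to\infty$ be sizes and let $M_n>0$. We call $(R_n,M_n)$ \emph{controlled} if there are $A<\infty$ and positive $\eps_n\to0$ such that
\begin{equation}\label{controlled}
N^+(r)\le AM_n(r/R_n)^{d-\eps_n}\qquad\text{for all sizes } r\le R_n .
\end{equation}
For an admissible pair of side $16^{-j}R_n$ we then write
\[
m_n(s,Q)=16^{jd}\,m(s,Q)/M_n .
\]
Most of the work goes into the next lemma.

\begin{lemma}\label{mainlemma}
Assume {\rm(C)}, {\rm(G)} and {\rm(L)}, and let $(R_n,M_n)$ be controlled. There are a subsequence and a number $\Lambda\in[0,\infty)$ such that, along the subsequence:
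\begin{itemize}
\item[(a)] for each $j\ge0$, $m_n-\Lambda g\to0$ uniformly over admissible pairs of side $16^{-j}R_n$;
\item[(b)] if $s_n$ converges at scale $R_n$, then $\nu_n/M_n\to\Lambda\mu$ in law, vaguely on $D$ and jointly with the convergence in {\rm(C)}.
\end{itemize}
\end{lemma}

\subsection{The main theorems}

\begin{theorem}\label{main}
Suppose a model satisfies {\rm(C)}, {\rm(G)} and {\rm(L)}. There is a function $\ell$, regularly varying at infinity with index $d$, such that the following holds whenever $s_n$ converges at scale $R_n$.
\begin{itemize}
\item[(i)] Jointly with the convergence in {\rm(C)}, $\nu_n/\ell(R_n)\to\mu$ in law, vaguely on $D$. The mean measures converge vaguely to $G(z)\,dA(z)$.
\item[(ii)] Suppose also that $\psi_n\to\psi$ uniformly on $\overline\Disk$. Suppose that, for some $d'<d$, the boundary $\psi_n(\partial\Disk)$ can be covered by $Ct^{-d'}$ disks of radius $t$ for all $t\in[1/R_n,1]$. Then
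\[
t\mapsto\gamma_n\bigl(\ell(R_n)t\wedge|\gamma_n|\bigr)
\]
converges in law, in the supremum norm, to $\SLE_\kappa$ in $D$ in its natural parametrization, stopped at $b$. Jointly with this, $|\gamma_n|/\ell(R_n)\to\mu(D)$ in law, and the means converge.
\end{itemize}
\end{theorem}

We verify the hypotheses in two cases.

For the first, let $\Gamma$ be a doubly periodic, locally finite planar graph with straight edges and strictly convex faces, carrying periodic positive conductances. Apply a linear map so that the edges have length at most $1$ and the random walk converges to isotropic Brownian motion. The domains are bounded by edges of $\Gamma$, and $a,b$ are at vertices. The curve is the loop erasure of the walk from $a$, conditioned to enter the domain and to leave it at $b$.

The second is the Dobrushin interface of the critical random-cluster model on $\mathbb Z^2$. We draw it on the medial lattice with its corners cut, so that it is simple, and count one step for each medial edge. The states are Dobrushin domains slit by initial segments of the interface.

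\begin{theorem}\label{examples}
\begin{itemize}
\item[(i)] Loop-erased walk on every such graph $\Gamma$ satisfies {\rm(C)}, {\rm(G)} and {\rm(L)} with $\kappa=2$. Hence it converges to $\SLE_2$ in the natural parametrization, in the sense of Theorem~\ref{main}.
\item[(ii)] For every $q\in[1,4]$, if the random-cluster interface satisfies {\rm(C)}, then it satisfies {\rm(G)} and {\rm(L)}, and the conclusions of Theorem~\ref{main} hold.
\end{itemize}
\end{theorem}

\begin{remark}
We do not determine the slowly varying factor in $\ell$. In the settings of \cite{LV,O1} it is asymptotically constant, while at $q=4$ a logarithmic correction is expected.

Part (ii) of Theorem~\ref{examples} is conditional. Convergence of the interface is proved in \cite{CDHKS} for $q=2$ and bounded domains, and in the preprint \cite{O2} for $1\le q\le4$ and uniformly approximated Jordan domains. Condition (C) asks for it in all Carath\'eodory limits, and we do not carry out that extension.

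Theorem~\ref{main} also covers critical self-avoiding walk if the hypotheses can be verified. We prove none of them for that model.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main} given Lemmas~\ref{growth} and~\ref{mainlemma}]
Let $c_2=g_0/(2C_1)$, and call a size $R$ \emph{balanced} if $N^-(R)\ge c_2N^+(R)$. Call a size $P\ge r_\eps$ an \emph{$\eps$-peak} if
\[
N^+(r)\le N^+(P)(r/P)^{d-\eps}\qquad\text{for all sizes } r\le P.
\]
By Lemma~\ref{growth}, applied with $\eps/2$, we have $N^+(R)R^{\eps-d}\to\infty$. So there are arbitrarily large $\eps$-peaks.

Suppose $P$ is an $\eps$-peak, $R\ge P$, and all sizes in $[P,R)$ are balanced. Then
\begin{equation}\label{peak}
N^+(r)\le(c_1c_2)^{-1}N^+(R)(r/R)^{d-\eps}\qquad\text{for all sizes } r\le R.
\end{equation}
For $P\le r<R$ this follows from Lemma~\ref{growth}. For $r<P$ it follows from the case $r=P$ and the definition of a peak.

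We claim that all large sizes are balanced. If not, take $\eps_n\to0$ and $\eps_n$-peaks $P_n\to\infty$, and let $R_n$ be the first unbalanced size with $R_n\ge P_n$. By \eqref{peak}, the sequence $(R_n,M_n)$ with $M_n=N^+(R_n)$ is controlled. Lemma~\ref{mainlemma}(a) with $j=0$ gives, along a subsequence,
\[
1\le\Lambda C_1+o(1),\qquad N^-(R_n)/M_n\ge\Lambda g_0-o(1).
\]
Thus $R_n$ is balanced for large $n$ in the subsequence, a contradiction.

It follows that for each $\eps$, \eqref{peak} holds for all large $R$. Hence $(R_n,N^+(R_n))$ is controlled for \emph{every} sequence of sizes $R_n\to\infty$, and the resulting $\Lambda$ is at least $1/C_1$.

For each large size $R$, choose a regular pair of side $R$ and set $\ell(R)=m/g$. Along the subsequence of Lemma~\ref{mainlemma},
\[
\ell(R_n)/M_n\to\Lambda,\qquad \ell(R_n/16)/M_n\to16^{-d}\Lambda .
\]
Since the sequence $R_n$ was arbitrary, $\ell(16R)/\ell(R)\to16^d$ and $\ell(R)\asymp N^+(R)$. Extend $\ell$ by setting $\ell(tR)=t^d\ell(R)$ for $1\le t<16$. Then $\ell$ is regularly varying with index $d$.

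If the $R_n$ are sizes, Lemma~\ref{mainlemma} shows that (i) holds along a subsequence of any subsequence, and hence it holds. (For the mean measures, use part (a) and tile by small squares.) For general $R_n$, pass to a subsequence along which the ratio of $R_n$ to the preceding size converges, and use the scaling of Minkowski content.

For (ii) we may again take $R=R_n$ to be a size. Let $\eps=(d-d')/2$. The points of $D_{s_n}$ at distance between $3r$ and $48r$ from the boundary are covered by $C(R/r)^{d'}$ admissible squares of side $r$. By \eqref{peak}, their mean number of visits is at most $C\ell(R)(r/R)^{\eps}$. The number of visits within distance $3$ of the boundary is $O(R^{d'})=o(\ell(R))$. So the mean number of visits within distance $\eta R$ of the boundary is at most $(C\eta^\eps+o(1))\ell(R)$. Therefore $\mu(D)$ has finite mean, and $\nu_n/\ell(R_n)\to\mu$ weakly as finite measures, with convergence of the mean total masses.

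Choose a coupling and parametrizations by $[0,1]$ in which, almost surely, this convergence holds and $\gamma_n\to\gamma$ uniformly. Let $\omega_n$ be the measure on $[0,1]$ that gives mass $1/\ell(R_n)$ to the end of each step. Any subsequential limit $\omega$ is mapped to $\mu$ by $\gamma$. Thus
\[
\omega[0,t]\le\mu(\gamma[0,t]),\qquad \omega[t,1]\le\mu(\gamma[t,1]).
\]
By Theorem~\ref{LRthm} the right sides add up to $\mu(D)=\omega[0,1]$, so both inequalities are equalities. The function $t\mapsto\mu(\gamma[0,t])$ is continuous. It is strictly increasing, since every time interval contains a subarc lying in $D$. Hence the distribution functions of $\omega_n$ and their inverses converge uniformly, which proves (ii).
\end{proof}

\subsection{Outline of the paper}

Section~\ref{sec2} uses only (C) and (G). It contains the proof of Lemma~\ref{growth} and the uniform integrability estimate. Lemma~\ref{mainlemma} is proved in Section~\ref{sec3}, where (L) is used once, at the end. Theorem~\ref{examples} is proved in Section~\ref{sec4}.

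\section{One-point estimates}\label{sec2}

\subsection{Hitting a disk}

\begin{lemma}\label{onepoint}
Fix $0<\delta\le1/3$. As $R\to\infty$, uniformly over states and points $z\in D_s$ with $\dist(z,\partial D_s)\ge R$,
\begin{equation}\label{hit}
\Prob_s\{\dist(z,\gamma)\le\delta R\}=(\delta R)^{2-d}G(z)[1+O(\delta^u)]+o(1).
\end{equation}
The constant in $O(\cdot)$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
It suffices to consider a sequence $(s_n,z_n,R_n)$ and pass to subsequences. Let $\rho_n=\dist(z_n,\partial D_{s_n})$, and choose $\varphi_n$ with $\varphi_n(0)=z_n$. We may assume that $(\varphi_n-z_n)/\rho_n$ and the preimages of the marked points converge.

Suppose the two limit points are distinct. By (C), we can couple $\gamma$ with $\SLE_\kappa$ in the same domain so that their distances to $z_n$, truncated at $\rho_n/2$, differ by $o(\rho_n)$ in probability. If $\rho_n/R_n$ is bounded, apply Theorem~\ref{LRthm} with the radii $(1\pm\delta)\delta R_n$. If $\rho_n/R_n\to\infty$, both sides of \eqref{hit} tend to zero.

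Suppose the two limit points coincide. Then $S(z_n)\to0$, so the right side of \eqref{hit} tends to zero. The length--area inequality in the spherical metric gives crosscuts that separate $z_n$ from both marked points and whose spherical diameters, after the map $w\mapsto(w-z_n)/\rho_n$, tend to zero. So there are $\eta_n\to0$, with $\eta_n\rho_n\ge1$, such that the crosscut lies either in a disk $B(x_n,\eta_n\rho_n)$ with $x_n\in\partial D_{s_n}$, or outside $B(z_n,\rho_n/\eta_n)$.

To reach $B(z_n,\rho_n/2)$, the curve must cross an annulus on the $z_n$ side of the crosscut. In the first case this is the annulus about $x_n$ with radii $\eta_n\rho_n$ and $\rho_n/2$. In the second it is the annulus about $z_n$ with radii $2\rho_n$ and $\rho_n/\eta_n$. The crossing is unforced, so by (G) the left side tends to zero.
\end{proof}

We record two consequences. Integrating \eqref{hit} gives, for fixed $\delta$ and uniformly over admissible pairs of side $r\to\infty$,
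\begin{equation}\label{meancontent}
r^{-d}\,\E_s\mu^{\delta r}(Q)=g(s,Q)+O(\delta^u)+o(1).
\end{equation}
Also, for every $\eps>0$,
\begin{equation}\label{multiscale}
\Prob_s\{\dist(z,\gamma)\le r\}\le C_\eps(r/R)^{2-d-\eps},\qquad 1\le r\le R\le\dist(z,\partial D_s).
\end{equation}
To see this, fix $\delta$ so small that the probability in \eqref{hit} is at most $(\delta/2)^{2-d-\eps}$ for large $R$. At the first integer time by which the curve has come within $\delta R$ of $z$, it is still at distance at least $\delta R/2$. Now iterate, using the Markov property.

\subsection{Subdividing a square}

Let $(s,Q)$ be admissible of side $R$. For $k\ge1$, divide $Q$ into squares $J$ of side $r=16^{-k}R\ge1$. Let $\tau_J$ be the first integer time by which $\gamma$ has hit $\overline{B(z_J,4r)}$, and let $s_J$ be the state at that time. On $\{\tau_J<\infty\}$, the pair $(s_J,J)$ is admissible and $\gamma[0,\tau_J]$ is at distance more than $2r$ from $J$. Hence
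\begin{equation}\label{recursion}
m(s,Q)=\sum_J\E_s[m(s_J,J);\tau_J<\infty].
\end{equation}
Let $g_J=g(s_J,J)$ if $\tau_J<\infty$, and $g_J=0$ otherwise.

\begin{lemma}\label{generation}
There is $C_2<\infty$ such that, with $g_0=1/(2C_2)$, the following holds for every fixed $k\ge1$. As $R\to\infty$, uniformly over admissible pairs,
\begin{align}
16^{-kd}\sum_J\Prob_s\{\tau_J<\infty\}&\le C_2\,g(s,Q)+o(1),\label{count}\\
16^{-kd}\sum_J\E_s\,g_J&=g(s,Q)+o(1),\label{mart}\\
16^{-kd}\sum_J\E_s[g_J;g_J\ge g_0]&\ge\tfrac12\,g(s,Q)-o(1).\label{reg}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{hit}, $\Prob_s\{\tau_J<\infty\}\le Cr^{-d}\int_JG+o(1)$. Summing over $J$ gives \eqref{count}.

The identity \eqref{recursion} also holds with $\mu^{\delta r}$ in place of $\nu$. Apply \eqref{meancontent} to both sides and use \eqref{count}. This gives \eqref{mart} with an additional error $O(\delta^u)$, and $\delta$ is arbitrary.

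Finally, by \eqref{count}, the terms with $g_J<g_0$ contribute at most $g(s,Q)/2+o(1)$ to \eqref{mart}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{growth}]
A convergent sequence of states supplies admissible pairs of arbitrarily large side with $g$ bounded below. Repeated use of \eqref{reg} with $k=1$ then produces regular pairs of every large size. For a regular pair, \eqref{hit} shows that the curve hits $B(z_Q,r/4)$ with probability at least $c$. So $N^-(r)\ge cr\ge1$ for large $r$.

By \eqref{recursion}, \eqref{reg} and $g_J\le C_1$, there is $c_1\in(0,1]$ such that for each $k\ge1$,
\[
N^-(16^kr)\ge c_116^{kd}N^-(r)\qquad\text{for all large } r.
\]
Choose $k$ with $c_1\ge16^{-k\eps}$. Pass from $r$ to $R$ in steps of ratio $16^k$, followed by at most one shorter step.
\end{proof}

\subsection{Uniform integrability}

Let $\mathcal R(z,r,\rho)$ be the event that $\gamma$ hits $\overline{B(z,r)}$, later leaves $B(z,\rho)$, and later enters $B(z,r)$.

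\begin{lemma}\label{noreturn}
If $1\le r\le\rho$ and $\overline{B(z,\rho)}\subset D_s$, then
\[
\Prob_s[\mathcal R(z,r,\rho)]\le C(r/\rho)^{\alpha/2}\,\Prob_s\{\dist(z,\gamma)\le r\}.
\]
\end{lemma}

\begin{proof}
We may assume $\rho\ge16r$. Put $t=\sqrt{r\rho}$, and condition on the curve up to the first hitting time $\tau$ of $\overline{B(z,r)}$. Let $V$ be the component of $D_\tau\cap B(z,t)$ that contains $B(z,r)$. The tip $\gamma(\tau)$ is on its boundary. The set $\partial V\cap D_\tau$ consists of crosscuts lying on $\partial B(z,t)$. One of them, $\xi$, separates $z$ from $b$. Let $\sigma$ be the first time after $\tau$ at which the curve hits $\xi$.

Suppose the curve leaves $B(z,\rho)$ between times $\tau$ and $\sigma$. Then it crosses the annulus with radii $t,\rho$ behind one of the other crosscuts. That crossing is unforced at time $\tau$.

Otherwise, on $\mathcal R(z,r,\rho)$, the curve enters $B(z,r)$ after time $\sigma$. To do so it crosses the annulus with radii $r,t/2$ inside $V$. At time $\sigma$ the tip is joined to $b$ through the far side of $\xi$, which is disjoint from $V$. So this crossing is unforced at time $\sigma$.

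In both cases (G) gives the bound $C(r/\rho)^{\alpha/2}$.
\end{proof}

Let $\eps_0=\min\{\alpha/16,(d-1)/2\}$.

\begin{lemma}\label{ui}
For every $\eta>0$ there is $T<\infty$ with the following property. Suppose $R$ is a size and
\begin{equation}\label{hyp}
N^+(r)\le M(r/R)^{d-\eps_0}\qquad\text{for all sizes } r\le R .
\end{equation}
Then $\E_s[(\nu(Q)/M-T)_+]\le\eta$ for all admissible pairs of side $R$.
\end{lemma}

\begin{proof}
Taking $r=1$ in \eqref{hyp} gives $M\ge R^{d-\eps_0}\ge R$. Fix $i\ge1$ and put $r_0=16^{-i}R$. We may assume $r_0\ge1$, since otherwise $\nu(Q)$ is bounded in terms of $i$.

For $x\in Q$, let $J_r(x)$ be the square of side $r$ in the subdivision of $Q$ that contains $x$. Call a visit $\gamma(t)=x\in Q$ \emph{good} if
\[
\gamma[\tau_{J_r(x)},t]\subset B(x,2\sqrt{rR})\qquad\text{for all sizes } r\le r_0 .
\]
Write $\nu(Q)=\nu_{\rm good}+\nu_{\rm bad}$.

\emph{Bad visits.} As $r$ decreases, the times $\tau_{J_r(x)}$ increase, and they are all at most $t$. If the visit is bad, there is therefore a size $r\le r_0$ such that, with $J=J_r(x)$ and $J'=J_{r/16}(x)$, the path $\gamma[\tau_J,\tau_{J'}]$ leaves $B(z_J,\sqrt{rR})$. When $r=1$ we replace $\tau_{J'}$ by $t$.

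In this case $\mathcal R(z_J,4r,\sqrt{rR})$ has occurred by time $\tau_{J'}$. Given $\F_{\tau_{J'}}$, the mean number of visits to $J'$ is at most $N^+(r/16)$. When $r=1$, the square $J$ receives at most $C\le CN^+(1)$ visits. Lemma~\ref{noreturn}, \eqref{multiscale} and \eqref{hyp} now give
\[
\E_s\nu_{\rm bad}\le C\sum_{r\le r_0}\Bigl(\frac Rr\Bigr)^2\Bigl(\frac rR\Bigr)^{2-d-\eps_0}\Bigl(\frac rR\Bigr)^{\alpha/4}M\Bigl(\frac rR\Bigr)^{d-\eps_0}\le CM\,16^{-i\alpha/8}.
\]

\emph{Good visits.} Condition on $\F_t$, with $x=\gamma(t)\in Q$, and consider the good visits $y$ made at times $t'\ge t$. At most $CR\le CM$ of them satisfy $|y-x|<2\sqrt R$.

If $r\le r_0$ and $|y-x|\ge2\sqrt{rR}$, then goodness of $y$ forces $\tau_{J_r(y)}>t$. A square $J$ of side $r$ with $\tau_J>t$ receives at most $N^+(r)$ visits in conditional mean. For $r<r_0$, the shell $2\sqrt{rR}\le|y-x|<8\sqrt{rR}$ meets at most $CR/r$ squares of side $r$. The rest of $Q$ is covered by $16^{2i}$ squares of side $r_0$. So the conditional mean number of good visits from time $t$ on is at most
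\[
CM+CM\sum_{r<r_0}(r/R)^{d-1-\eps_0}+16^{2i}M\le C(i)M .
\]
Summing over the visits $x$ to $Q$ gives $\E_s\nu_{\rm good}^2\le2C(i)M\,m(s,Q)\le2C(i)M^2$.

Altogether, $\E_s[(\nu(Q)/M-T)_+]\le C16^{-i\alpha/8}+2C(i)/T$. Choose $i$ and then $T$.
\end{proof}

\section{Proof of Lemma~\ref{mainlemma}}\label{sec3}

\subsection{A law of large numbers}

The next lemma turns bounds on means, valid in all states, into almost sure bounds.

\begin{lemma}\label{lln}
Let $(R_n,M_n)$ be controlled and let $0\le\lambda\le\Lambda<\infty$. Suppose that for every $j\ge0$, uniformly over admissible pairs of side $16^{-j}R_n$,
\begin{equation}\label{bounds}
\lambda g-o(1)\le m_n\le\Lambda g+o(1).
\end{equation}
If $s_n$ converges at scale $R_n$, then the measures $\nu_n/M_n$ are vaguely tight on $D$. Every subsequential limit $\nu_\infty$, taken jointly with the curve, satisfies
\[
\lambda\mu\le\nu_\infty\le\Lambda\mu\qquad\text{almost surely}.
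\]
\end{lemma}

\begin{proof}
Tightness follows from \eqref{controlled}. We prove the upper bound; the lower bound is the same with the signs reversed.

Consider admissible pairs $(s_n,Q)$ of side $R=16^{-j}R_n$, with $j$ fixed. Replacing $(R_n,M_n)$ by $(16^{-j}R_n,16^{-jd}M_n)$, we may assume $j=0$. Fix $\eta>0$. We will choose $\delta$, $T$ and $L$, in this order and independently of $k$. Then we let $n\to\infty$, and finally $k\to\infty$.

Divide $Q$ into squares $J$ of side $r=16^{-k}R$, and put
\[
X_J=16^{kd}\nu(J)/M_n-\Lambda r^{-d}\mu^{\delta r}(J).
\]
Then $X_J=0$ if $\tau_J=\infty$, and
\[
16^{-kd}\sum_JX_J=\nu(Q)/M_n-\Lambda R^{-d}\mu^{\delta r}(Q).
\]
Apply \eqref{bounds} and \eqref{meancontent} to $(s_J,J)$. If $\delta$ is small enough, then for each $k$ and all large $n$,
\begin{equation}\label{condmean}
\E[X_J\mid\F_{\tau_J}]\le\eta\qquad\text{on }\{\tau_J<\infty\}.
\end{equation}

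Let $L\ge5$, and let $\sigma_J$ be the first integer time after $\tau_J$ at which $\gamma\notin B(z_J,Lr)$. Define $X_J'$ in the same way as $X_J$, but using only $\gamma[0,\sigma_J]$, and with the first term truncated at $T$. Then
\[
|X_J'|\le T':=T+\Lambda\delta^{d-2}.
\]
For large $n$, \eqref{controlled} implies \eqref{hyp} at size $r$ with $M=2A16^{-kd}M_n$. So by Lemma~\ref{ui} we can choose $T$ such that truncation changes $X_J$ by at most $\eta$ in conditional mean. Stopping at $\sigma_J$ has no effect outside $\mathcal R(z_J,4r,Lr)$, and on that event it changes the truncated variable by at most $2T'$. By Lemma~\ref{noreturn} we can choose $L$ such that, once $16^k>L$,
\begin{equation}\label{trunc}
\E|X_J-X_J'|\le2\eta\,\Prob\{\tau_J<\infty\}.
\end{equation}

Let $Y_J=X_J'-\E[X_J'\mid\F_{\tau_J}]$. It is $\F_{\sigma_J}$-measurable, bounded by $2T'$, and zero if $\tau_J=\infty$. Suppose $|z_J-z_{J'}|>(L+5)r$ and both $\tau_J,\tau_{J'}$ are finite. Then these times are different, and $\tau_J<\tau_{J'}$ implies $\sigma_J\le\tau_{J'}$. Conditioning at the later of the two times gives $\E[Y_JY_{J'}]=0$. Each square has at most $CL^2$ closer neighbors, so by \eqref{count},
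\[
\E\Bigl(\sum_JY_J\Bigr)^2\le CL^2T'^2\sum_J\Prob\{\tau_J<\infty\}\le CL^2T'^2\,16^{kd}.
\]
Combining this with \eqref{condmean}, \eqref{trunc} and \eqref{count}, we obtain
\begin{equation}\label{llnbound}
\limsup_{n\to\infty}\E\Bigl[\bigl(\nu(Q)/M_n-\Lambda R^{-d}\mu^{\delta r}(Q)\bigr)_+\Bigr]\le C\eta+CLT'16^{-kd/2}.
\end{equation}

Now fix a square of side $16^{-j}$ in the limit domain, such that the closed concentric disk of radius $2\cdot16^{-j}$ lies in $D$. The corresponding pairs are admissible for large $n$. The mean of $\nu_\infty$ on the interior of such a square is at most $2A16^{-jd}$. Since $d>1$, $\nu_\infty$ almost surely gives no mass to a fixed line. The same is true of $\mu$.

For fixed $\rho$, the $\mu^\rho$-measure of the square is a continuous function of the trace in the Hausdorff metric. So we can pass to the limit in \eqref{llnbound}. Letting $k\to\infty$, using Theorem~\ref{LRthm}, and then letting $\eta\to0$, we find that $\nu_\infty\le\Lambda\mu$ on this square. This holds simultaneously for all such squares in the nested $16$-adic grids, and the inequality of measures follows.
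\end{proof}

\subsection{Remainder of the proof}

Let $(R_n,M_n)$ be controlled. Let $\K_{j,n}$ be the closure of the set of points $(g,m_n)$ coming from admissible pairs of side $16^{-j}R_n$. For fixed $j$ and large $n$ it lies in $[0,C_1]\times[0,2A]$. Pass to a subsequence along which $\K_{j,n}\to\K_j$ in the Hausdorff metric for every $j$.

In this notation \eqref{recursion} reads
\begin{equation}\label{recursion2}
m_n(s,Q)=16^{-kd}\sum_J\E_s[m_n(s_J,J);\tau_J<\infty].
\end{equation}
Together with \eqref{count}, this shows that $m\le2AC_2\,g$ for all $(g,m)\in\K_j$. Let $\lambda$ and $\Lambda$ be the infimum and supremum of $m/g$ over the points of $\bigcup_j\K_j$ with $g>0$. They are finite, and \eqref{bounds} holds. If we show that $\lambda=\Lambda$, then \eqref{bounds} is part (a) of Lemma~\ref{mainlemma}, and Lemma~\ref{lln} gives part (b).

\emph{Step 1: the extremes are approached by regular pairs.} Let $\lambda_j$ and $\Lambda_j$ be the minimum and maximum of $m/g$ over the points of $\K_j$ with $g\ge g_0$. We claim that $\Lambda_j\to\Lambda$ and $\lambda_j\to\lambda$.

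Take $(g,m)\in\K_j$ with $g>0$, and let $k\ge1$. In \eqref{recursion2}, bound $m_n(s_J,J)$ by $\Lambda_{j+k}g_J+o(1)$ when $g_J\ge g_0$, and by $\Lambda g_J+o(1)$ otherwise. By \eqref{mart} and \eqref{reg},
\[
m\le\Lambda g-\tfrac12(\Lambda-\Lambda_{j+k})g .
\]
So $\Lambda-\Lambda_{j+k}\le2(\Lambda-m/g)$ for all $k\ge1$. The right side can be made arbitrarily small by the choice of $j$ and $(g,m)$. The proof for $\lambda$ is the same.

\emph{Step 2: two states of constant density.} Choose $j_n\to\infty$ so slowly that
\[
R_n'=16^{-j_n}R_n\to\infty,\qquad j_n\eps_n\to0,
\]
and the Hausdorff distance from $\K_{j,n}$ to $\K_j$ tends to zero uniformly over $j\le2j_n$. Put $M_n'=16^{-j_nd}M_n$. Then $(R_n',M_n')$ is controlled, and it satisfies \eqref{bounds} with the same $\lambda,\Lambda$. By Step 1, there are admissible pairs $(s_n,Q_n)$ and $(s_n',Q_n')$ of side $R_n'$, with $g\ge g_0/2$, such that
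\[
m_n(s_n,Q_n)-\Lambda g(s_n,Q_n)\to0,\qquad m_n(s_n',Q_n')-\lambda g(s_n',Q_n')\to0 .
\]
The lower bound on $g$ shows that the centers of the squares are $\theta$-regular at scale $R_n'$ for a fixed $\theta>0$. Along a subsequence, both sequences of states therefore converge at scale $R_n'$, with these centers as base points.

Couple the two curves as in (L). Let $(\gamma,\nu_\infty)$ and $(\gamma',\nu_\infty')$ be a joint subsequential limit, with the counting measures normalized by $M_n'$. Let $\mu,\mu'$ be the content measures, and let $Q_0$ be the closed unit square centered at $0$.

By Lemma~\ref{ui} the means converge, so $\E\nu_\infty(Q_0)=\Lambda\,\E\mu(Q_0)$. By Lemma~\ref{lln}, $\nu_\infty\le\Lambda\mu$. The same reasoning applies to the second curve with the lower bound. Hence, almost surely,
\begin{equation}\label{pure}
\nu_\infty=\Lambda\mu\quad\text{and}\quad\nu_\infty'=\lambda\mu'\qquad\text{on }Q_0 .
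\end{equation}

\emph{Step 3: a common arc.} Realize the convergence almost surely, with the curves converging uniformly in the disk coordinates. With probability at least $c$, the event in (L) occurs for infinitely many $n$. On this event, pass to a further subsequence along which the time intervals of the common subpaths converge. We obtain nontrivial subarcs $K$ of $\gamma$ and $K'$ of $\gamma'$, both in $Q_0$, which are translates of each other. They have the same Minkowski content, so $\mu(K)=\mu'(K')>0$.

Split the counting measure of the first discrete curve into the part that comes from the common subpath and the rest. Any limit of the first part is carried by $K$. Any limit of the second is carried by the parts of $\gamma$ before and after $K$. These two sets meet in a $\mu$-null set, which is also $\nu_\infty$-null. So the normalized number of steps in the common subpath converges to $\nu_\infty(K)$. For the same reason it converges to $\nu'_\infty(K')$. By \eqref{pure},
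\[
\Lambda\mu(K)=\lambda\mu'(K').
\]
Thus $\lambda=\Lambda$, and Lemma~\ref{mainlemma} is proved. \qed

\section{Proof of Theorem~\ref{examples}}\label{sec4}

The domain Markov property is standard for both models. We verify (L) in the following form. For large $r$ we construct a measure $\pi_r$, of mass at least $c$, on paths in $B(0,0.45r)$ of diameter at least $cr$. It does not depend on the state. For each $\theta$-regular $(s,z)$, translated by the lattice period nearest to $z$, we construct disjoint events $E_\beta$ such that
\begin{equation}\label{overlap}
\beta\text{ is a subpath of }\gamma\text{ on }E_\beta,\qquad \Prob_s(E_\beta)\ge c\,\pi_r(\beta).
\end{equation}
This gives the coupling required in (L).

By compactness, it is enough to obtain $c>0$ along any sequence of states that converges at scale $r$ with base point $z$. In the constructions we put $z$ at the origin and measure lengths in units of $r$.

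\subsection{Loop-erased walk}

Let $Z(x;y)$ be the total weight of walks from $x$ to $y$ in the domain. We indicate a subdomain by a subscript, and we sum when $x$ or $y$ is a set. The graph $\Gamma$ satisfies the assumptions of Chelkak \cite{Ch}. We use the Harnack, weak Beurling and Green's function bounds in Section 2 of that paper, and two further results, valid in every simply connected discrete domain.
\begin{itemize}
\item For boundary edges $a,x,b$, let $[xb]$ be the boundary arc not containing $a$. Then
\[
Z(a;[xb])\asymp[Z(a;x)Z(a;b)/Z(x;b)]^{1/2}
\]
\cite[Theorem 3.5]{Ch}.
\item If two opposite sides of a quadrilateral are at extremal distance $L\ge1$, then the total weight of the walks between the other two sides is at least $cL$. Here discrete and continuous extremal distances are comparable \cite[Theorems 4.8 and 7.1, and Section 6]{Ch}.
\end{itemize}

\emph{Condition} (G). For $\mathbb Z^2$ this is proved in \cite[Section 4.5]{KS}. By the equivalence of the annulus and quadrilateral conditions in \cite[Section 2]{KS}, and the Markov property, it is enough to prove the following. Let $U$ be a quadrilateral with two opposite sides on the same boundary arc between $a$ and $b$, and let $L$ be the extremal distance between the other two sides. Then $\gamma$ crosses $U$ with probability at most $1/2$ when $L$ is large.

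Condition on the first and last edges of the walk, so that $a$ and $b$ become boundary edges. Choose a boundary edge $x$ between the two boundary sides of $U$. For $v\in(ax)$ and $w\in(xb)$, a walk from $a$ to $w$ must meet every path from $v$ to $b$. So by Fomin's identity \cite{Fo}, the expected weight of the walks from $v$ to $w$ that meet $\gamma$ is
\[
Z(a;w)Z(v;b)/Z(a;b).
\]
Sum over $v$ and $w$. By the first result above, the sum is at most $C$. The walks that start or end at $x$ add at most $C$.

If $\gamma$ crosses $U$, it meets every walk in $U$ between the two boundary sides. Apply the second result to the discrete quadrilateral formed by the edges in $U$ that are connected to the crossing. It shows that these walks have total weight at least $cL$. Hence the crossing probability is at most $C/L$.

\emph{Condition} (C). Uchiyama \cite[Theorem 5.5]{U}, extending \cite{Su,YY}, considers planar walks that satisfy the invariance principle. He proves that the driving function of the chordal loop-erased walk converges to that of $\SLE_2$, uniformly over grid domains of large inner radius. By periodicity the base point is immaterial, and by reversibility so is the direction of the walk. Given the crossing condition, convergence of the driving functions implies convergence of the curves in the disk \cite[Theorem 1.5 and Corollary 1.7]{KS}. This is (C).

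\emph{Condition} (L). Let $f=Z(\cdot\,;a)$ and $h=Z(\cdot\,;b)$. We evaluate functions at the nearest vertex. By (C), the walk from $a$ to $b$ meets $B(0,1/2)$ with probability at least $c$. By Harnack's inequality and the lower bound on Green's function in that disk, the walks that do so have weight at most $Cf(0)h(0)$. Thus
\begin{equation}\label{factor}
Z(a;b)\le Cf(0)h(0).
\end{equation}

Let $H_a$ be the image of a small fixed half disk about the preimage of $a$ in $\Disk$. By the invariance principle and the weak Beurling estimate, there is a vertex $v\in H_a$, at bounded hyperbolic distance from $0$, with the following property. The walk from $v$ leaves $H_a$ through each of the two boundary arcs adjacent to $a$ with probability at least $1/3$, and through the crosscut with probability at most $1/10$.

Let $f^*$ be the maximum of $f$ outside $H_a$. By the maximum principle, there is a path from outside $H_a$ to $a$ on which $f\ge f^*$. It separates $v$ from one of the two arcs, so $f(v)\ge f^*/3$. Consequently
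\begin{equation}\label{local}
Z_{H_a}(v;a)\ge f(v)-f^*/10\ge f(v)/2\ge cf(0).
\end{equation}
The same holds at $b$.

Let $W=(-0.4,0.3)\times(-0.1,0.1)$. Extend $H_a$ and $H_b$ by tubes of fixed shape to disjoint domains $U_a$ and $U_b$, in such a way that
\begin{itemize}
\item $U_a\supset B(-0.3,0.05)$, and $U_a$ meets $\overline W$ only in $\{\Re<-0.2\}$;
\item $U_b\supset B(0.3,0.05)$, and $U_b$ meets $\overline W$ only in $\{\Re>0.2\}$.
\end{itemize}
For a path, take its initial segment before the first visit to $W\cap\{\Re>0.2\}$. Let $\Phi$ be the maximal final part of that segment that lies in $W\cap\{\Re>-0.2\}$. We take $E_\beta=\{\Phi(\gamma)=\beta\}$.

Consider walks of the following form. The first part, $X$, goes from $a$ until it leaves $U_a\cup W$, and it leaves at a vertex $y\in B(0.3,0.02)$. The second part goes from $y$ to $b$ in $U_b$. By \eqref{local} and Harnack's inequality, the second parts have total weight at least $ch(0)$ for each $y$. They can meet $X$ only in $\{\Re>0.2\}$, so $\Phi(\gamma)$ equals $\Phi$ of the loop erasure of $X$. For each exit edge, the forward and backward loop erasures of $X$ have the same distribution \cite[Section 7.2]{La}. We may therefore erase the loops of $X$ backward.

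Now restrict $X$ further. It first runs in $U_a$ until it hits $B(-0.3,0.02)$. By \eqref{local}, Harnack's inequality and the upper bound on Green's function, these initial walks have weight at least $cf(0)$. It then runs until it leaves $B(-0.3,0.04)$. By Harnack's inequality, its exit distribution is at least $c$ times that of a walk from the center.

Let $Y$ be a walk started from the latter distribution and stopped on leaving $W$. Restrict it to the event that it leaves in $B(0.3,0.02)$ and does not return to $\{\Re\le-0.2\}$ after reaching $\{\Re\ge0\}$. This event has probability at least $c$, and the law of $Y$ does not depend on the state. We use $Y$ as the last part of $X$.

The earlier part of $X$ avoids $W\cap\{\Re\ge-0.2\}$. So the backward loop erasures of $X$ and $Y$ agree after their last visits to $\{\Re\le-0.2\}$. Before that visit, by our condition on $Y$, neither has reached $W\cap\{\Re\ge0\}$. Hence they have the same value of $\Phi$, a path in $W$ of diameter at least $1/3$.

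Let $\pi_r$ be the distribution of this path under the restricted law of $Y$. We have shown that
\[
\Prob_s(E_\beta)\ge c\,\frac{f(0)h(0)}{Z(a;b)}\,\pi_r(\beta).
\]
With \eqref{factor}, this gives \eqref{overlap}.

\subsection{Random-cluster interfaces}

For $1\le q\le4$, we use the following facts from \cite[Theorems 3--6 and their proofs]{DST}.
\begin{itemize}
\item The interface satisfies the condition of \cite{KS}, which is (G).
\item A rectangle of fixed shape has an open crossing with probability at least $c$, under any boundary condition imposed at a distance comparable to its size. The same holds for dual-open crossings.
\item The law of the configuration in a box, given the configuration outside the doubled box, is within a constant factor of its law under the infinite-volume measure $\mathbb Q$.
\end{itemize}
We orient the interface so that the wired cluster is on its left.

Choose a simple curve from $a$ to $b$ in the limit domain that meets $[-0.3,0.3]^2$ only in the vertical diameter, traversed upward. By (C) and the support theorem for $\SLE$ \cite{TY}, with probability at least $c$ the interface follows this curve closely until it first reaches height $-0.1$ in the square. Stop it at that time and condition on such an initial segment $\gamma_0$. We may assume that the part of $\gamma_0$ in the square lies in the strip $|\Re|<0.01$.

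Let $W=[-0.02,0.02]\times[0.1,0.2]$. Consider the medial paths $\beta$ that cross $W$ from bottom to top, stopped on reaching these sides. Call $\beta$ \emph{present} if the edges along its left side are open and those along its right side are dual-open. Put
\[
\pi_r(\beta)=\mathbb Q\{\beta\text{ is present}\}.
\]
With probability at least $c$, a slightly taller rectangle has an open vertical crossing in its left half and a dual-open vertical crossing in its right half. Some present path then lies between them. So $\pi_r$ has mass at least $c$. By the third fact, $\beta$ is present with conditional probability at least $c\,\pi_r(\beta)$ given $\gamma_0$.

Take a thin tube along the polygonal line through
\[
0.05-0.2i,\quad -0.2-0.2i,\quad -0.2+0.15i,\quad 0.05+0.15i .
\]
Let $E_\beta$ be the event that all of the following occur:
\begin{itemize}
\item the initial segment is as above and $\beta$ is present;
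\item an open path in the tube joins the left side of $\gamma_0$ to the left side of $\beta$;
\item a dual-open path in the mirror image of the tube joins their right sides.
\end{itemize}
On $E_\beta$, the path $\beta$ has the wired cluster on its left and the dual-wired cluster on its right, so it is a subpath of the interface. The events $E_\beta$ are disjoint. Indeed, distinct present paths are disjoint, and an open path entering $W$ from the left cannot cross the left one to reach the right one.

It remains to bound the probability of the two connections, given $\gamma_0$ and the presence of $\beta$. Enlarge the tube slightly, and let $H$ be the part of the larger tube that lies between $\gamma_0$ and $\beta$, on their left. Condition on all edges outside $H$. The boundary condition is wired along each of the two arcs. So the configuration in $H$ dominates the restriction to $H$ of the free measure on the whole larger tube.

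Under that measure the smaller tube is crossed lengthwise with probability at least $c$, by the second fact and the FKG inequality. Such a crossing contains the required open path. The dual connection uses different edges, and the same argument applies to it conditionally on the first. This proves \eqref{overlap} and completes the proof of Theorem~\ref{examples}. \qed

\end{document}
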